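# Arnold diffusion for generic analytic perturbations of quasi-convex integrable systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Arnold's diffusion conjecture for quasi-convex integrable Hamiltonians in the real-analytic category, in any number $n\ge3$ of degrees of freedom. For a residual set of analytic perturbations $P$, and for every sufficiently small $\epsilon\ne0$, the system $h(p)-\epsilon P(p,q)$ has an orbit visiting any prescribed finite sequence of open sets along the energy surface.

## 1. Introduction

Let $n\ge3$, $\mathbb T=\mathbb R/\mathbb Z$, and let $h$ be smooth on a closed ball $B\subset\mathbb R^n$. Let $\Sigma$ be a connected, relatively open subset of $h^{-1}(e)\cap\operatorname{int}B$ on which $h$ is *quasi-convex*: $\omega=\nabla h\neq0$, and $h''$ is positive definite on $\omega^\perp$. We study
$$H(p,q)=h(p)-\epsilon P(p,q),\qquad (p,q)\in B\times\mathbb T^n .$$

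A *polynomial* means a real trigonometric polynomial in $q$ with coefficients polynomial in $p$. Let $X$ be any Fréchet space, continuously included in $C^\infty(B\times\mathbb T^n)$, that contains the polynomials as a dense subspace. The main example is the Banach space of real-analytic functions that are holomorphic in the complex neighbourhood of $B\times\mathbb T^n$ of a fixed width and continuous on its closure. Entire functions and $C^\infty$ functions are other examples.

**Theorem.** *There is a residual set of $P\in X$ with the following property. For any open sets $U_1,\dots,U_l$ meeting $\Sigma\times\mathbb T^n$, there is $\epsilon_0>0$ such that, for every $0<|\epsilon|<\epsilon_0$, some orbit in $\{H=e\}$ visits $U_1,\dots,U_l$ in this order.*

For example, for $h=|p|^2/2$, a generic analytic $P$ and any $\rho>0$, the energy surface carries a $\rho$-dense orbit for all small $\epsilon\neq0$.

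**Previous results.** Arnold gave the first example of diffusion [1]. He conjectured that, in the general case and for small $\epsilon$, orbits connect neighbourhoods of any two tori in one component of an energy level [2].

Following Mather's announcement [20], the conjecture was proved for convex $h$ in the *smooth* category. For three (or two and a half) degrees of freedom this is due to Cheng [9, 10], Kaloshin–Zhang [17] and Marco [19]. For all $n$ it is due to Cheng–Xue [11]; see also [5]. These theorems are *cusp-generic*: they allow exceptional perturbations in every cusp, and do not give all small $\epsilon$ along a generic ray.

Analytic genericity was known when the unperturbed system already has hyperbolicity. See Gelfreich–Turaev [15] for a priori chaotic maps, and Chen–de la Llave [8] and Delshams–Zhang [13] for a priori unstable systems. The last paper describes the analytic a priori stable problem as wide open. Fayad, Paradela, Saprykina and Seara [14] recently constructed particular analytic a priori stable families that drift for a sequence of parameter values.

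**What is new.** The theorem solves the analytic a priori stable problem for quasi-convex $h$ in every dimension. It also gives diffusion for *all* small $\epsilon$, which strengthens the known results even in $C^\infty$. We do not treat non-convex $h$, and we do not estimate the diffusion time.

**Method.** Analytic perturbations cannot be localized, so the averaged systems at strong resonances cannot be redesigned freely. We start from a polynomial $P_0$ and choose the resonant path afterwards, crossing each resonance of $P_0$ almost perpendicularly. An arbitrarily small perturbation then creates a chain of normally hyperbolic cylinders along the whole path (§§3–5).

The splitting of separatrices is exponentially small, and we never estimate it. An obstruction to drift forces a continuum of action-minimizing homoclinic orbits. A maximum principle shows that this has large codimension, so that $\epsilon$ is just one more parameter (§§6–7).

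Chains of cylinders come from [9, 17, 19, 20], and the weight $\sin^2\pi\xi$ in §3.4 comes from Arnold's example. We use pseudographs as in Bernard [3] and Mandorino [18], and recurrence as in Gidea–de la Llave–Seara [16]. Lemma 9 is inspired by [15] and by Bernard–Contreras [4]. Transferring first-order conditions from smooth to analytic perturbations is an idea of Broer–Tangerman [7]. No earlier diffusion theorem is used.

## 2. Negligible sets

Let $Y$ be a separable Fréchet space, with a countable dense subset $Y_0$. Call a subset *negligible* if it is covered by countably many Souslin sets, each of which meets all translates of some finite-dimensional subspace in Lebesgue null sets. Negligible sets are Haar null, and therefore have empty interior [12].

**Lemma 1.** *Let $\mathcal G\subset Y\times\mathbb R^k$ be an $F_\sigma$ set. Call $(P,\nu)\in\mathcal G$ rigid if there are $Q_1,\dots,Q_{k+1}\in Y_0$ and $N\in\mathbb N$ such that*
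$$\Big(P+\sum t_iQ_i,\ \nu'\Big)\in\mathcal G,\quad |t|+|\nu'-\nu|<1/N\quad\Longrightarrow\quad |t|\le N|\nu'-\nu| .$$
*The projection to $Y$ of the set of rigid points is negligible.*

*Proof.* Fix $N$ and the $Q_i$, which must be independent. The points violating the implication form an $F_\sigma$ set, so those satisfying it form a Borel set. Over a translate of $\operatorname{span}(Q_i)$, this Borel set is locally the graph of a Lipschitz function of $\nu$. Its projection to that $(k+1)$-dimensional translate is therefore null. ∎

This gives a **counting principle**. Consider $k+1$ equations $\Phi(P,\nu)=0$, with $\nu\in\mathbb R^k$. Assume that $\Phi$ is continuous, that it is $C^1$ in finite-dimensional families, and that $\partial_P\Phi$ is a continuous linear map. Every solution at which $\partial_P\Phi$ is onto is rigid. So such solutions exist only for a negligible set of $P$. Our equations will be defined locally, and countably many charts suffice.

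## 3. Mechanical systems on tori

Consider $\ddot x=\nabla V(x)$ on a flat torus $M$, with energy $E=\frac12|\dot x|^2-V$. Where $E+V>0$, orbits are geodesics of the Jacobi metric $\sqrt{2(E+V)}\,|dx|$. "Length" refers to this metric. Transversality of connecting orbits is meant within the energy level. The *trace* of an orbit is its image in $M$.

### 3.1. Calibrated orbits

A periodic orbit $\gamma$ of energy $E>-\min V$ is *calibrated* if there is a smooth closed 1-form $\alpha$, identified with a vector field, such that:

- $\Theta:=E+V-\frac12|\alpha|^2\ge0$;
- $\gamma$ is an integral curve of $\alpha$ in $\{\Theta=0\}$, and contains every integral arc of $\alpha$ lying in that set;
- at some point of $\gamma$, the Hessian $\Theta''$ is positive definite transversally to $\gamma$.

The *cost* of a curve is its length minus $\int\alpha$. It is nonnegative.

**Lemma 2.** *Let $\dim M\ge2$.*

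*(a) A calibrated orbit is hyperbolic, and is the only shortest closed curve in its homology class. In a smooth family $\gamma_E$ of calibrated orbits, the period satisfies $T'(E)<0$.*

*(b) A calibrated orbit has two homoclinic orbits with different traces. So does the equilibrium at a unique, nondegenerate minimum of $V$.*

*Proof.* (a) Only curves running along $\gamma$ have zero cost, which proves minimality.

With $\eta=\dot x-\alpha$, the Hamiltonian is $E+\frac12|\eta|^2+\alpha\cdot\eta-\Theta$. The linearized flow along $\gamma$ satisfies
$$\tfrac{d}{dt}(\delta x\cdot\delta\eta)=|\delta\eta|^2+\Theta''(\delta x,\delta x).$$
The form $\delta x\cdot\delta\eta$ descends to the tangent space of the energy level modulo the flow direction. There it increases strictly over one period. Hence the Poincaré map has no eigenvalue of modulus one.

The length $J(E)$ of $\gamma_E$ satisfies $J'=T$. Also $J(E')\le\int_{\gamma_E}\sqrt{2(E'+V)}\,|dx|$, with equality at $E'=E$. Thus $J''<0$.

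(b) This is the usual minimizing-chain argument; compare [6]. Use the Lagrangian $\hat L=\frac12|\dot x-\alpha|^2+\Theta$, whose extremals are the orbits. For the equilibrium take $\alpha=0$ and $E=-\min V$.

Pass to the cover with deck group $H_1(M,\mathbb Z)/\mathbb Z[\gamma]$. Minimize the action between two copies of $\gamma$, in a time tending to infinity. Arcs of zero action lie on the copies. Hence the minimizers spend a bounded time outside any given neighbourhood of the copies, and each passage between copies has a definite action. A subsequence therefore converges to a finite chain of connecting orbits. None of these meets a copy in finite time, since its concatenation with that copy would be a minimizer, hence a smooth orbit.

So the homoclinic classes generate the deck group as a semigroup. For a periodic orbit this gives two different homoclinics. They are not reverses of each other, since reversal changes the limiting orbit. For the equilibrium it gives two homoclinics with independent classes. ∎

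### 3.2. Transversality

**Lemma 3.** *Consider one or two connecting orbits between the hyperbolic orbits of Lemma 2. Assume they have the same energy and different traces, and that neither trace is contained in a given closed set $Z\subset M$.*

*For each of them there is a function $b$ on a disc of dimension $j=\dim M-1$, depending smoothly on the system and the energy, whose critical points are the nearby connecting orbits. Nondegenerate critical points correspond to transversal orbits. Variations of $V$ supported off $Z$ produce arbitrary, independent first variations of the 2-jets of these functions.*

*Proof.* Geodesics with different traces cross at countably many points, and a connecting geodesic has countably many self-crossings. The times at which a transported Lagrangian subspace meets the vertical are isolated.

So each trace has a point outside $Z$ with a neighbourhood that meets only one arc of the orbits concerned, and over which the unstable and stable sheets are graphs $du^u$ and $du^s$. Let $b$ be the restriction of $u^u-u^s$ to a transversal disc. A variation $\dot V$ supported just upstream of the disc leaves $u^s$ unchanged and changes $u^u$ by $\int\dot V\,dt$. This is an arbitrary function near the centre of the disc. ∎

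Non-transversality means $db=0$ and $b''v=0$ for a unit vector $v$. These are $2j$ equations in $2j-1$ unknowns. Suppose a space of perturbations approximates all variations supported off $Z$. The counting principle then gives, outside a negligible set:

**(T1)** At a fixed energy, all such connecting orbits are transversal.

**(T2)** In a one-parameter family, two such orbits with different traces are never both non-transversal.

### 3.3. Turning a corner

Let $g_1,g_2$ be non-parallel primitive lattice vectors, and let $\ell_i\subset M$ be the closed line through $0$ directed by $g_i$. Let $W_i\ge0$ be a trigonometric polynomial, invariant along $g_i$, that vanishes exactly on $\ell_i$ and is transversally nondegenerate there. Put $\mu=W_1W_2$.

**Lemma 4.** *Let $V=\mu\Omega$ with $\Omega>0$ smooth. Then $\ell_i$ is a calibrated orbit for every $E>0$. The average of $V$ along $g_i$ has a unique, nondegenerate minimum, at $\ell_i$. For a nonempty open set of $\Omega$, there is a transversal heteroclinic orbit of energy $1$ from $\ell_1$ to $\ell_2$.*

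*Proof.* Take $\alpha=\sqrt{2E}\,g_i/|g_i|$, so that $\Theta=V$. The average of $V$ along $g_i$ is $W_i$ times a positive function.

For the last claim start with $\Omega=1$. Take an unstable orbit of $\ell_1$ and a stable orbit of $\ell_2$ with different traces. Stop the first at $x_1$ and start the second at $x_2$, where each $x_i$ is a simple point lying neither on the lines nor on the other trace. Join $x_1$ to $x_2$ by a shortest geodesic.

The resulting broken geodesic passes near each $x_i$ only once, and does not double back there. Round the two corners inside small balls. Add to $V$ a uniformly small function, supported in these balls and vanishing on the curve, whose normal derivative makes the curve an orbit of energy $1$. The new potential is still $\mu\Omega$ with $\Omega>0$. By Lemma 3, a further small change makes the orbit transversal. ∎

### 3.4. Crossing a resonance

Use Euclidean coordinates $(\xi,z)\in\mathbb R\times\mathbb R^{d-1}$, $d\ge2$. Let $\Gamma_1\subset\mathbb R^{d-1}$ be a lattice whose shortest vector has length $4R$, and let
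$$g=(1,a),\qquad |a|\le R/1000. \tag{1}$$
Put $M=\mathbb R^d/(\Gamma_1+\mathbb Zg)$, $\zeta=z-a\xi$ and $\|\zeta\|=\operatorname{dist}(\zeta,\Gamma_1)$.

Let $U(\xi)\ge0$ be smooth and 1-periodic, vanish exactly at the integers, and have $U''(0)>0$. Put $\mu=\sin^2\pi\xi$, so that $U\asymp\mu$. Fix a smooth $\Gamma_1$-periodic function $W(\zeta)$ that equals $\|\zeta\|^2/2$ for $\|\zeta\|\le R$ and is at least $R^2/2$ elsewhere.

**Lemma 5.** *There are $\delta_0>0$ and a $C^2$-neighbourhood of $W$ in $C^\infty(M)$ such that, for $\Omega$ in this neighbourhood and $0<\delta<\delta_0$, the potential $V=U+\delta\mu\Omega$ has the following properties.*

*(a) There is a smooth family $\gamma_E$, $E>0$, of calibrated orbits of class $g$. As $E\to\infty$, their traces converge to the line minimizing the average of $V$ along $g$.*

*(b) For all small $E>0$, there is a heteroclinic orbit from $\gamma_E$ to its time reversal.*

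*Proof.* **Estimates.** Consider a periodic orbit of class $g$ and energy $E$, with $\dot\xi>0$ and $|\zeta|\le R/100$. Write it as $z=z_E(\xi)$, and let a prime denote $d/d\xi$. Put $y=\dot z$. Let $T$ be the period and $(w,\bar y)$ the velocity at $\xi=0$. Constants in the proof of (a) are independent of $E,\delta,\Omega$.

The equations of motion give
$$(\dot\xi^2/2)'=U'+O(\delta\sqrt\mu),\qquad \dot\xi\,y'=\delta\mu\nabla_z\Omega .$$
Integrating from the nearest integer, we obtain
$$\dot\xi^2\asymp w^2+\mu,\qquad y'=O(\delta\sqrt\mu),\qquad y-\bar y=O(\delta\mu). \tag{2}$$
Thus $z_E'=\bar y/\dot\xi+O(\delta)$, and so $\bar yT=a+O(\delta)$. Since $w\lesssim1/T\lesssim1+w$, it follows that
$$z_E'=O(\mu^{-1/2}),\qquad 2E=w^2+|\bar y|^2\lesssim T^{-2}. \tag{3}$$

The oscillation of $\zeta$ is at most $2|a|+O(\delta)$. Moreover $\int\mu\nabla_z\Omega\,dt=0$, and $\nabla_z\Omega$ is close to $\zeta$. Hence in fact $|\zeta|<R/200$.

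**Calibration.** Choose a smooth $\Gamma_1$-periodic map $\chi:\mathbb R^{d-1}\to\mathbb R^{d-1}$ with $|\chi|\le R$, and $\chi(\rho)=\rho$ for $|\rho|\le R/2$. For $|\zeta|\le R/100$,
$$W(\zeta+\rho)-W(\zeta)-\nabla W(\zeta)\cdot\chi(\rho)\ge c\|\rho\|^2 . \tag{4}$$
Indeed, the left side equals $\|\rho\|^2/2$ when $\|\rho\|\le R/2$, and exceeds $R^2/10$ otherwise. With a smaller $c$, the inequality holds for $\Omega$ at each fixed $\xi$.

Put $\rho=z-z_E(\xi)$ and define
$$u(\xi,z)=\int_0^\xi(\dot\xi+y\cdot z_E')\,d\xi+\bar y\cdot\rho+(y-\bar y)\cdot\chi(\rho),$$
where $\dot\xi$ and $y$ are evaluated on the orbit. The form $\alpha=du$ descends to $M$. Put $v=(D\chi^{\mathsf T}-\mathrm{Id})(y-\bar y)$, so that $v=O(\delta\mu\|\rho\|)$. Then
$$\partial_zu=y+v,\qquad \partial_\xi u=\dot\xi+y'\cdot\chi-v\cdot z_E' .$$
Since $\dot\xi z_E'=y$, the two terms $y\cdot v$ cancel in $\frac12|du|^2$, leaving
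$$\tfrac12|du|^2=E+V(\xi,z_E)+\nabla_zV(\xi,z_E)\cdot\chi+\tfrac12|v|^2+\tfrac12(y'\cdot\chi-v\cdot z_E')^2 .$$
By (2) and (3), the last two terms are $O(\delta^2\mu\|\rho\|^2)$. For small $\delta$, inequality (4) therefore gives
$$\Theta\ge c'\delta\mu\|\rho\|^2 . \tag{5}$$
On $\{\mu=0\}$ we have $\alpha=(w,\bar y)$, which is transversal to that set. So the orbit is calibrated.

**Existence.** Up to an additive constant, the average of $V$ along $g$ is $\delta$ times a function $C^2$-close to $W/2$. It has a unique minimum, which is nondegenerate and near $0$. For large $E$, classical averaging continues the corresponding line to an orbit of the kind considered above.

The set of energies with such an orbit is open, by hyperbolicity and the improved bound on $\zeta$. It is closed in $(0,\infty)$, by (2), (3) and the invariance of $\{\xi=\dot\xi=0\}$. Lemma 2 gives uniqueness, and hence smooth dependence on $E$. This proves (a).

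**The heteroclinic orbit.** Now fix $\delta$ and $\Omega$. Constants may depend on them, but not on $E\le1$. Work in $\mathbb R^d$ and write $\gamma(\xi)=(\xi,z_E(\xi))$. Let $D\subset\{\xi=-\frac12\}$ be the closed disc of radius $R$ about $\gamma(-\frac12)$. We shall choose $\kappa>0$ small, then $\lambda\in\Gamma_1$ long, and then $E$ so small that $\sqrt E\,|\lambda|$ is small.

For a large integer $N$, take a shortest curve among those made of three arcs:

- one from $\gamma(-N)$ to a point $x\in D$;
- one from $x$ to a point $x'\in D+\lambda$, staying in $\{\xi\ge-\frac34\}$;
- one from $x'$ to $\gamma(-N)+\lambda$.

One competitor follows $\gamma$ to $\xi=0$, moves by $\lambda$ in that hyperplane, and returns along $\gamma+\lambda$. Its length is $-2u(\gamma(-N))+\sqrt{2E}\,|\lambda|$.

Each outer arc has length at least $-u(\gamma(-N))-C$, so the middle arc has bounded length. If $|\lambda|>C/\kappa$, the middle arc must reach $\{\xi=-\kappa\}$. Its first and last points there, $w_1$ and $w_2$, lie within Euclidean distance $C/\kappa$ of $x$ and $x'$. Since $u(\gamma(0))=0$ and $|du|\le C(\sqrt E+|\xi|)$, we get
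$$|u(w_1)|+|u(w_2-\lambda)|\le C(\kappa^2+\sqrt E\,|\lambda|).$$
Comparison with the competitor now bounds three nonnegative quantities by $C(\kappa^2+\sqrt E\,|\lambda|)$: the cost of the part before $w_1$, the cost of the reversed part after $w_2$, and the length between $w_1$ and $w_2$.

In the slab $|\xi+\frac12|\le\frac14$ we have $\partial_\xi u\ge c$. By (5), the cost per unit Euclidean length there is at least $c(\|\rho\|^2+\vartheta^2)$, where $\vartheta$ is the angle with $\nabla u$. A descent from $-\frac12$ to $-\frac34$ therefore has a definite cost. So the half-space constraint is inactive, and all three arcs are geodesics.

These geodesics have bounded curvature in the slab. Small cost then forces $x$ to be near the centre of $D$, and both tangent directions at $x$ to be near that of $\nabla u$. The first variation in $x\in D$ shows that there is no corner at $x$. The same holds at $x'$.

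Let $N\to\infty$. A subsequence converges to a complete geodesic whose past half and reversed future half have finite cost. This is the required orbit. ∎

## 4. A resonant path for a dense set of perturbations

By quasi-convexity, $p\mapsto\omega/|\omega|$ is a local diffeomorphism from $\Sigma$ to the sphere. Call $p$ *rational* if $\mathbb R\omega(p)$ is a rational line. An *edge* is a short compact arc in $\Sigma$, with rational endpoints, on which $\omega$ stays in a rational plane $\Pi$. A *polygon* is a simple arc made of finitely many edges.

Let $L$ be a rational subspace containing $\omega(p)$. Averaging $P(p,\cdot)$ along $L$ gives a potential $V$ on $\mathbb T^n/L$, and a mechanical system
$$\tfrac12h''(p)y\cdot y-V(x),\qquad y\in L^\perp .$$
For $L=\Pi$ we call this the *edge system* at $p$. At a vertex, with $L=\mathbb R\omega(p)$, we call it the *vertex system*. Each edge at a vertex $p_j$ determines a primitive class $g$ in the vertex torus, namely the direction of $\omega(p)$ modulo $\omega(p_j)$ for $p$ on the edge.

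**Proposition 6.** *Given $U_1,\dots,U_l$, there is a dense set of $P_*\in X$ admitting a polygon with the following properties.*

**(S0)** *The polygon passes in order through points $p^1,\dots,p^l$, interior to edges, such that $U_i$ meets $\{p^i\}\times(q+\Pi)$ for every $q$.*

**(S1)** *If $p$ is interior to an edge, $k\in\mathbb Z^n\setminus\Pi^\perp$ and $k\cdot\omega(p)=0$, then the $k$-th Fourier coefficient of $P_*$ vanishes at $p$.*

**(S2)** *At every point of a closed edge, the edge potential has a unique, nondegenerate minimum. This equilibrium has a transversal homoclinic orbit.*

**(S3)** *For each vertex and adjacent edge, the vertex system has a smooth family $\gamma_E$, $E>0$, of hyperbolic periodic orbits of class $g$, with $T'(E)<0$. Each has a transversal homoclinic orbit. As $E\to\infty$, their traces converge to the line over the minimum of the edge potential.*

**(S4)** *At each inner vertex, at some energy, there is a transversal heteroclinic orbit from the family of the incoming edge to that of the outgoing edge.*

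Additive constants in the potentials are ignored here.

*Proof.* **The polygon.** It suffices to approximate a polynomial $P_0$. Take a finite set $\mathcal K$ of primitive vectors such that every harmonic of $P_0$ is a multiple of one of them. Include all primitive vectors up to a large norm. Then every subtorus annihilated by no element of $\mathcal K$ is dense enough for (S0).

Choose a simple arc in $\Sigma$ through the projections of the $U_i$, in order. Let it cross the hypersurfaces $k\cdot\omega=0$, $k\in\mathcal K$, transversally, one at a time, and at rational points.

At such a *crossing*, scale the metric on the vertex torus $\mathbb R^d/\Gamma$, $d=n-1$, so that $\xi=k\cdot x$ is a Euclidean coordinate. Write $\Gamma=\Gamma_0+\mathbb Z(1,s)$ with $\Gamma_0\subset\{\xi=0\}$. By Dirichlet's theorem, there are $N\ge1$ and $m\in\Gamma_0$ with $|Ns-m|$ as small as we like. Put
$$a=s-m/N,\qquad \Gamma_1=\Gamma_0+\mathbb Z\,m/N\subset\Gamma_0/N .$$
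Then (1) holds, and $\Gamma_1+\mathbb Z(1,a)=\Gamma+\mathbb Z(1,a)$. So the vertex torus is a finite cover of the torus $M$ of §3.4. A closed curve of class $(1,a)$ in $M$ has connected preimage. In particular, its homoclinic orbits lift to homoclinic orbits.

The rational direction $(1,a)$ determines a rational plane containing $\omega$, and hence an arc in $\Sigma$ transversal to the hypersurface. Deform our path to follow this arc near the crossing. Now approximate the path by a polygon whose vertices are the crossings and some *corners*. The corners lie on none of the hypersurfaces, and the two edges at a corner have different planes. Treat the two endpoints as corners, with an arbitrary second direction.

The edge potentials and corner potentials of $P_0$ are constant. At a crossing, its potential is a function $U(\xi)$. After a small polynomial change of $P_0$, using only multiples of $k$, each such $U$ has a unique, nondegenerate minimum. Translate $\xi$ to put this minimum at $0$, and translate $z$ so that the line $\zeta=0$ contains $x=0$.

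**The perturbation.** At each vertex $p_j$, let $M_j$ and $\mu_j$ be the torus and weight of §3.3 or §3.4. Let $Y$ consist of those $Q\in X$ that satisfy (S1) and whose vertex potentials have the form $\mu_j\Omega_j$ with $\Omega_j\in C^\infty(M_j)$. Regard $Y$ as a closed subspace of $X\times\prod_jC^\infty(M_j)$.

Choose smooth functions $\phi_j(p)\ge0$ that sum to $1$ on the polygon, with $\phi_j(p_j)=1$, and with $\phi_j=0$ on edges not adjacent to $p_j$. Every function
$$\sum_j\phi_j(p)\,\mu_j\Omega_j \tag{6}$$
satisfies the linear conditions defining $Y$. It is a $C^\infty$-limit of polynomials in $Y$, with convergence of the $\Omega_j$. To see this, approximate the $\Omega_j$ by trigonometric polynomials. Then approximate each Fourier coefficient by a polynomial in $p$, keeping its values at the vertices and at the finitely many points relevant to (S1).

In (6), take $\Omega_j=W$ at crossings, and take $\Omega_j$ from the last claim of Lemma 4 at corners. Each edge potential is then a convex combination of two functions having a unique, nondegenerate minimum at the origin.

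Hence there is a nonempty open set of $Q\in Y$ for which the edge potentials have unique, nondegenerate minima and Lemmas 4 and 5 apply. Fix a small $\delta$, and shrink this open set so that $P_*=P_0+\delta Q$ is as close to $P_0$ as desired.

Only transversality remains. The functions (6) provide all variations of a vertex potential supported off $\{\mu_j=0\}$. They also provide all variations of an edge potential supported off the origin, because the average of $\mu_j$ is positive there.

Apply (T2), with parameter $E$ at vertices and parameter $p$ on edges. Together with Lemma 2(b), it gives the transversal homoclinics in (S2) and (S3), for $Q$ outside a negligible set. If $n=3$, the edge system is a pendulum and (S2) needs no such argument. Finally, (S4) follows from Lemma 4 at corners. At crossings it follows from Lemma 5(b) and (T1) at rational energies. ∎

## 5. Blocks

Fix $P_*$ and its polygon, and let $\epsilon>0$.

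### 5.1. Rescaling

At a point $p^0$ of the polygon, choose unimodular coordinates $q=(x,t)\in\mathbb T^d\times\mathbb T$ with $\omega_t>0$, where $\omega=\omega(p^0)$. Solve $H=e$ for $p_t$, and set $p_x=p_x^0+\sqrt\epsilon\,y$. In the time $s=\sqrt\epsilon\,t/\omega_t$, the reduced Hamiltonian is
$$K=\epsilon^{-1/2}\omega_x\cdot y+\tfrac12Ay\cdot y-P(p^0,x,t)+O(\sqrt\epsilon).$$
Here $A$ represents $h''|_{\omega^\perp}$. The error estimate holds with derivatives in $(x,y)$, for bounded $y$.

Let $\mathcal P$ be the return map to $t=0$. Let $F=\mathcal P^N$ be an iterate corresponding to $s=1+O(\sqrt\epsilon)$. We compare $F$ with two kinds of *model*.

**Vertex models.** Choose coordinates with $\omega_x=0$. Let $G$ be the vertex system of $P_*$ and $F_0$ its time-one map. Let $\Lambda_0$ be the union of the $\gamma_E$ over a compact energy interval on which one transversal homoclinic orbit continues.

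**Edge models.** Choose $x=(\theta,\zeta)$ with $\Pi=\{\zeta=0\}$, and write $y=(I,\eta)$. Let $V(\zeta)$ be the edge potential of $P_*$. Completing the square,
$$G:=\tfrac12Ay\cdot y-V(\zeta)=\tfrac12a_0I^2+G^\perp(\zeta,\eta+b_0I),\qquad a_0>0,$$
where $G^\perp$ is the edge system. Let $\Lambda_0$ be the annulus $|I|\le2$ over the equilibrium of $G^\perp$. Let $F_0$ be the time-one map of $G$ followed by any translation in $\theta$. Finitely many continuous branches of homoclinic orbits suffice in (S2), so these models form a compact family.

In both cases $\Lambda_0$ has action-angle coordinates in which $F_0(\theta,I)=(\theta+\varpi(I),I)$, with $\varpi'>0$. Fix a compact interval in the interior of the range of $I$, called the *core*. For edge models take $[-1,1]$.

At a vertex, averaging shows that $F\to F_0$ as $\epsilon\to0$ and $P\to P_*$, with any fixed number of derivatives on compact sets.

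On an edge, suppose that $p^0$ is at distance at least $D_0\sqrt\epsilon$ from the vertices. Then $F$ approaches a model *uniformly in $p^0$* as $D_0\to\infty$, $\epsilon\to0$ and $P\to P_*$. Indeed, in the frame rotating with velocity $\omega_x/\sqrt\epsilon$, the time integral of a harmonic $k\notin\Pi^\perp$ is at most
$$C|P_k(p^0)|\min\big(1,\sqrt\epsilon/|k\cdot\omega(p^0)|\big).$$
This tends to zero uniformly, by (S1). The Fourier tail is uniformly small, and the usual Gronwall estimate gives convergence of the flows.

In both cases, integration over one period also gives, in $C^1$,
$$\theta\circ\mathcal P=\theta+\mathrm{const}+(\sqrt\epsilon/\omega_t)\big(\{\theta,G\}+o(1)\big). \tag{7}$$
Here $\theta$ has been extended to a fixed function near $\Lambda_0$.

A *block* is a rescaled system so close to a model that the constructions below apply. The required closeness is uniform over the edge models. With its chart and $N$ fixed, a block is defined for an open set of $(P,\epsilon)$.

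### 5.2. Standard facts

We use the persistence theorem for normally hyperbolic manifolds [22], Moser's twist theorem [23], and basic twist map theory [21]. The tangential growth in the models is polynomial, so any fixed finite regularity is available. Fix a large $r$.

**(B1)** There is a compact, normally hyperbolic, $\mathcal P$-invariant annulus $\Lambda$ of class $C^{r+2}$, bounded by KAM circles lying beyond the core. It contains every orbit that stays in a fixed neighbourhood of the model's core annulus. The annulus, its manifolds $W^{u,s}$, and their fibre projections $\pi^{u,s}$ are $C^r$-close to those of the model on compact parts. KAM circles are as closely spaced as we wish.

The cited theorems give this for $F$. The map $\mathcal P$ commutes with $F$ and is close to a symmetry of the model. By local maximality it sends a KAM circle to an $F$-invariant circle in the persistent manifold. The two circles meet by exactness, and then coincide by minimality. This gives invariance under $\mathcal P$.

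**(B2)** After adding an exact form to the Liouville form $\lambda$, there are coordinates $(\theta,I)$ on $\Lambda$ with $\lambda|_\Lambda=I\,d\theta$. By (7), $f=\mathcal P|_\Lambda$ is an exact positive twist map. Extend it to a twist map of $\mathbb T\times\mathbb R$, with generating function $a(\theta,\theta')$.

By Birkhoff's theorem, every essential invariant circle is a Lipschitz graph $\gamma=\{I=u'(\theta)\}$. Applying the twist estimate to a large fixed power of $F$ shows that its Lipschitz constant is small. Its *class* is $c=u(\theta+1)-u(\theta)$. There is a constant $\beta$ such that
$$u(\theta')-u(\theta)\le a(\theta,\theta')-\beta, \tag{8}$$
with equality along orbits in $\gamma$.

**(B3)** These objects depend continuously on $K\in C^r$. In finite-dimensional families they are jointly $C^5$ in the variables and parameters. Their first variations are bounded linear functions of the variation of $K$ in $C^r$. This is the persistence theorem with the parameters included as centre variables.

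Varying $P$ by $Q$ varies $K$ by a nonvanishing multiple of $Q|_{H=e}$. So variations from $X$ approximate every compactly supported $C^r$ variation of $K$. We may therefore check surjectivity in the counting principle with localized variations.

In particular, we may use any Hamiltonian perturbation of the flow inside the suspension of $\Lambda$. Such a perturbation extends by a retraction with symplectically orthogonal fibres, which keeps $\Lambda$ invariant.

### 5.3. Homoclinic maps

In a **vertex block**, the transversal homoclinic orbit gives a point $z(x)\in W^u(x)\cap W^s$ for $x$ in a long compact strip of the universal cover of $\Lambda$. This map need not be periodic in $\theta$. Put $z'=z$ and $\Delta=0$, and omit $\tau$ from the formulas below.

In an **edge block**, start with a flow-box time $\tau$ for $G^\perp$ near a long piece of its homoclinic orbit. Thus $\tau\circ F_0=\tau+1$. By interpolation on a fundamental domain, replace $\tau$ by a nearby function satisfying $\tau\circ F=\tau+1$. Let $\Psi^s$ be its Hamiltonian flow.

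For $x\in\Lambda$ near the core and $\tau\in[-2,3]$, there are locally unique $z,z',\Delta$ with
$$z\in W^u(x),\qquad \tau(z)=\tau,\qquad z'=\Psi^\Delta(z)\in W^s .$$
This follows from the implicit function theorem. In the model, $\Psi^s$ changes the value of $G^\perp$, and (S2) gives transversality in the remaining directions. The point $z$ is homoclinic when $\Delta(x,\tau)=0$.

In both cases put $\sigma_\tau(x)=F^k(\pi^sz')$. In the model this is a shear preserving $I$ and independent of $\tau$. Fix $k$ so that its twist is positive.

Let $\mathcal A$ be the action of $F$, so that $F^*\lambda-\lambda=d\mathcal A$. Integrate $\lambda$ from $x$ to $z$ in the unstable fibre, then along $\Psi$ to $z'$, and then in the stable fibre to $\pi^sz'$. Add the action of $F^k$ at $\pi^sz'$, and call the result $S(x,\tau)$.

The fibres are the characteristic leaves of $W^{u,s}$, by invariance of the symplectic form and the rate conditions. Write $\sigma_\tau(\theta,I)=(\theta',I')$. With the appropriate sign convention for $\Psi$, Stokes' theorem gives
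$$dS=I'd\theta'-I\,d\theta+\Delta\,d\tau . \tag{9}$$
Applying $F$ to the path gives
$$\sigma_{\tau+1}F=F\sigma_\tau,\qquad S(Fx,\tau+1)-S(x,\tau)=\mathcal A(\sigma_\tau x)-\mathcal A(x). \tag{10}$$

By twist, we may regard $S$ as a function of $(\theta,\theta',\tau)$. For an invariant graph $\gamma$ with class in the core, define
$$\mathcal L(\theta',\tau)=\min_\theta\,[u(\theta)+S(\theta,\theta',\tau)]-u(\theta').$$
Since $u'$ has small Lipschitz constant, the bracket is strictly convex in $\theta$. Its minimizer is the point $x\in\gamma$ whose image $\sigma_\tau x$ lies over $\theta'$. Thus $\mathcal L$ is $C^1$, and
$$\partial_{\theta'}\mathcal L=I'-u'(\theta'),\qquad \partial_\tau\mathcal L=\Delta(x,\tau). \tag{11}$$
Let $m$ be the minimum of $\mathcal L$ over $\theta'\in[0,1]$ and $\tau\in[-1,2]$. Let $\mathcal Z$ be the set where it is attained.

## 6. Three generic properties

Fix a block. Each lemma of this section holds **for $P$ outside a negligible set, simultaneously for all $\epsilon$** for which the block is defined. All invariant graphs considered have class in the core.

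**Lemma 7.** *No invariant graph has rational rotation number.*

*Proof.* By (8), a periodic orbit on such a graph minimizes the periodic action $\sum a(\theta_i,\theta_{i+1})$. The Hessian is positive semidefinite, with negative entries between neighbours. By Perron–Frobenius, it is positive definite when $\theta_0$ is held fixed. Eliminating the other variables leaves a function $b(\theta_0)$.

If the minimum is degenerate, then $b'=b''=b'''=0$. A variation of $a$ near one point of the orbit varies this jet arbitrarily. These are three equations in $(\theta_0,\epsilon)$, so the counting principle excludes this case.

Otherwise all periodic points on the graph are hyperbolic. An arc between consecutive ones lies in both an unstable and a stable curve. Choose two points of this arc with rational abscissae and different orbits. The vertical distance between the two curves vanishes at both abscissae. Perturbations supported near the two points vary these distances independently. This gives two equations in $\epsilon$ alone, which are again excluded. ∎

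**Lemma 8.** *In an edge block, neither $\tau\mapsto\Delta(x,\tau)$ nor $\tau\mapsto\Delta(\sigma_\tau^{-1}x,\tau)$ vanishes on an interval, for any $x$.*

*Proof.* Otherwise choose four nearby rational values $\tau_i$ in that interval. The corresponding homoclinic points $z_i$ lie on different orbits.

Perturb $K$ near a point far in the past of $z_i$, so as to move $W^u$ near $z_i$ along $\Psi$. This changes $\Delta$ at $\tau_i$. It changes neither the four germs of $\sigma$ nor the other three values of $\Delta$. We obtain four independent equations in the three variables $(x,\epsilon)$. ∎

Now let $\gamma$ have irrational rotation number, and let $\mathcal M\subset\mathbb T$ be the minimal set of its circle map $f_\gamma$. Call a homoclinic point of $\mathcal Z$ *spread* if each of its neighbourhoods in $\mathcal Z$ projects onto a set containing an open $\theta'$-interval that meets $\mathcal M$.

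**Lemma 9.** *No invariant graph has uncountably many spread points.*

*Proof.* Let $\mathcal G\subset X\times\mathbb R^4$ consist of the pairs $(P,\nu)$, with $\nu=(\epsilon,c,\beta,m)$, arising from all invariant graphs. It is locally closed, by Arzelà–Ascoli. We show that a graph $\gamma$ with uncountably many spread points gives a rigid point of $\mathcal G$. Lemma 1 then finishes the proof.

**Choice of perturbations.** Choose six spread points whose homoclinic points $z_1,\dots,z_6$ lie on different orbits. Far in the past of $z_i$, take a small ball in the extended phase space that avoids the suspension of $\Lambda$ and the other five orbits. Let $\phi_i$ be a variation of $K$ supported in this ball, and equal to a function of time alone near the orbit.

This variation leaves $a$ and the six germs of $\sigma$ unchanged. The integral of $\lambda$ along an unstable fibre is
$$\int_x^z\lambda=\sum_{j\ge1}\big[\mathcal A(F^{-j}z)-\mathcal A(F^{-j}x)\big].$$
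So $\phi_i$ changes $S$ at $z_i$ by $-\int\phi_i\,ds$. Normalize it so that the variation of $S$ at $z_j$ is $\delta_{ij}$.

For $t\in\mathbb R^5$ put $t_6=-(t_1+\dots+t_5)$ and $|t|=\max_{i\le6}|t_i|$. Choose small neighbourhoods $\mathcal Z_i\subset\mathcal Z$ of the six points, on which the first variation of $S$ along $\sum t_j\phi_j$ is within $|t|/40$ of $t_i$. The projection of $\mathcal Z_i$ contains an open interval $J_i$ meeting $\mathcal M$. By compactness, there is $n_0$ such that every backward orbit of $f_\gamma$ enters every $J_i$ within $n_0$ steps.

Only now choose $Q_1,\dots,Q_5$ in the countable dense subset of $X$, approximating the variations $\phi_i-\phi_6$. By (B3), we can arrange that the first variations along $\sum t_iQ_i$ satisfy
$$|\dot a|\le\frac{|t|}{20n_0}\ \text{ along }\gamma,\qquad |\dot S-t_i|\le\frac{|t|}{20}\ \text{ on }\mathcal Z_i . \tag{12}$$

**The maximum principle.** Let $(P+\sum t_iQ_i,\tilde\nu)\in\mathcal G$ be close to $(P,\nu)$, and mark its objects with tildes. The function
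$$w(\theta)=u(\theta)-\tilde u(\theta)-(c-\tilde c)\theta$$
is periodic. Along orbits in $\gamma$, (8) is an equality for $u$ and an inequality for $\tilde u$. Subtracting gives
$$w(f_\gamma\theta)-w(\theta)\ge-\frac{|t|}{20n_0}-C|\tilde\nu-\nu|-o(|t|).$$
Iterate backwards from a minimum point of $w$. For each $i$ we find $\theta'\in J_i$ with
$$w(\theta')\le\min w+|t|/20+C|\tilde\nu-\nu|+o(|t|). \tag{13}$$

There is a point of $\mathcal Z_i$ over this $\theta'$. At the corresponding triple $(\theta,\theta',\tau)$,
$$u(\theta')-u(\theta)=S-m,\qquad \tilde u(\theta')-\tilde u(\theta)\le\tilde S-\tilde m .$$
Subtracting and using (12), we get
$$w(\theta')-w(\theta)\ge-t_i-|t|/20-C|\tilde\nu-\nu|-o(|t|).$$
Together with (13), this gives
$$-t_i\le|t|/10+C|\tilde\nu-\nu|+o(|t|),\qquad i=1,\dots,6 .$$
Since $\sum_{i\le6} t_i=0$, we have $\max_i(-t_i)\ge|t|/5$. Hence $|t|\le C'|\tilde\nu-\nu|$, which is rigidity. ∎

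## 7. Drift

Assume that the conclusions of §6 hold. Let $\mathcal U$ be an open, forward invariant subset of $\{H=e\}$. In a block, put
$$O=\{x\in\Lambda:\ \mathcal U\cap W^s(f^jx)\ne\emptyset\text{ for some }j\in\mathbb Z\},\qquad \mathcal R=\overline O .$$
The set $O$ is open and $f$-invariant.

**Lemma 10.** *Let $x\in\mathcal R$. In a vertex block, $\sigma(x)\in\mathcal R$. In an edge block, if $\Delta(x,\cdot)$ takes both signs on an interval, then $\sigma_\tau(x)\in\mathcal R$ for some $\tau$ in that interval.*

*Proof.* We use the inclination lemma [16, 24]. It says that if a disc of the unstable dimension meets $W^s$ transversally at a point of $W^s(x_1)$, then its $j$-th iterate contains a disc whose $C^1$ distance from $W^u_{\rm loc}(f^jx_1)$ tends to zero.

By Poincaré recurrence, $x$ is a limit of recurrent points $x_1\in O$. Hence $\mathcal U$ contains discs converging in $C^1$ to any given compact part of $W^u(x)$.

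In a vertex block these discs meet $W^s$ near $z(x)$, by transversality. In an edge block, define $\Delta$ with such a disc in place of $W^u(x)$. It still takes both signs, so it has a zero. In either case we obtain points of $O$ converging to the required image. ∎

The same proof applies to a transversal heteroclinic map between two blocks.

**Lemma 11.** *In a vertex block, let $v_1',v_2'$ be Lipschitz graphs of small slope over a long interval, $F$-invariant where defined. Suppose that*
$$v_i(\theta(Fx))-v_i(\theta(x))-\mathcal A(x),$$
*which is constant on the $i$-th graph, has the same value for $i=1,2$. Put $\psi=v_2-v_1$. Then, away from the ends, $\psi'$ has a zero in every interval of a fixed length, and $\psi$ is constant if it is monotone.*

*Proof.* Call the common value $-\beta$, and let $F_i$ be the induced maps of the line. Regard $\mathcal A$ as the generating function of $F$. The function $\theta\mapsto v_i(\theta)+\mathcal A(\theta,\theta')$ is strictly convex. Therefore $v_i(\theta')-v_i(\theta)\le\mathcal A(\theta,\theta')-\beta$, with equality when $\theta'=F_i\theta$. It follows that
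$$\psi\circ F_1\le\psi\le\psi\circ F_2 .$$
Both $F_i$ move points in the same direction, by amounts bounded above and away from zero. The two claims follow. ∎

Say that a class $c$ is *reached* if there is a semiconcave function $v$, with $v(\theta+1)=v(\theta)+c$, such that $(\theta,v'(\theta))\in\mathcal R$ at every point of differentiability. We then also call $v$ reached.

**Proposition 12.** *If one class in the core is reached, then all are.*

*Proof.* The operator $Tv(\theta')=\min_\theta[v(\theta)+a(\theta,\theta')]$ preserves reached functions and their classes. Its images are uniformly semiconcave, so the set of reached classes is closed.

Suppose the proposition fails. After replacing $(\theta,I)$ by $(-\theta,-I)$ if necessary, there is a reached class $c$ in the core such that no class in some interval $(c,c+\eta)$ is reached.

**Step 1: every reached function $v$ of class $c$ is $C^1$.** A corner of $v$ is never a minimizer in the definition of $Tv$. By compactness, the points of some neighbourhood $J+\mathbb Z$ of the corner miss the minimum by a definite amount.

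Take a smooth $\phi$ with $\phi(\theta+1)=\phi(\theta)+1$ and $\phi'$ supported in $J+\mathbb Z$. For small $s>0$, the minimizers for $T(v+s\phi)$ avoid $J+\mathbb Z$. So the class $c+s$ is reached, a contradiction.

**Step 2: gluing.** Fix a reached function $u$ of class $c$. We claim:

**(G)** Suppose $u+\psi$ is semiconcave on a short interval $[\theta_0,\theta_1]$, the graph of its derivative lies in $\mathcal R$, and $\psi'(\theta_0)=0$. Then $\psi\le\psi(\theta_0)$ on this interval.

Otherwise there is a point $\theta_2$ with $\psi'(\theta_2)>0$ and $0<\psi(\theta_2)-\psi(\theta_0)<\eta$. Replace $u'$ by $u'+\psi'$ on $[\theta_0,\theta_2]$ and its integer translates. The new jump at $\theta_2$ is downward, so the primitive is semiconcave. Its class is reached and lies in $(c,c+\eta)$, a contradiction.

For $\psi\in C^1$, (G) implies that $\psi'\le0$ to the right of any zero of $\psi'$. Apply this to the periodic function $Tu-u$, which is $C^1$ by Step 1. It must be constant. Hence $\gamma=\operatorname{graph}u'$ is invariant.

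By Lemma 7, its rotation number is irrational. We now contradict Lemma 9.

**Step 3: vertex blocks.** The graph of $(u+\mathcal L)'$ is $\sigma(\gamma)$, which lies in $\mathcal R$ by Lemma 10. By (10), Lemma 11 applies to $u$ and $u+\mathcal L$. If the strip was chosen long enough, $\mathcal L'$ has a zero well to the left of $[0,1]$.

By (G), $\mathcal L$ is nonincreasing from there on. By Lemma 11, it is constant on $[0,1]$. So every point of $\mathcal M\cap(0,1)$ is spread.

**Step 4: edge blocks, local continuation of minimizers.** Here $\mathcal L$ is periodic in $\theta'$. By (11), its critical points in $\theta'$ correspond to points $x\in\gamma$ with $\sigma_\tau x\in\gamma$. By (10), $F$ carries those for $\tau$ to those for $\tau+1$, preserving the critical values.

So $\min_{\theta'}\mathcal L$ is 1-periodic in $\tau$. The set $\mathcal Z$ extends to a nonempty closed subset of $\mathbb T\times\mathbb R$ invariant under
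$$(\theta',\tau)\mapsto(F_\gamma\theta',\tau+1), \tag{14}$$
where $F_\gamma$ is the circle map induced by $F$. Its points are homoclinic, by (11). It contains no vertical segment, by Lemma 8.

Let $(\theta_0,\tau_0)\in\mathcal Z$ with $\tau_0\in[0,1]$. Choose $\tau_-<\tau_0<\tau_+$ arbitrarily close to $\tau_0$, with $\mathcal L(\theta_0,\tau_\pm)>m$. For $\theta'$ near $\theta_0$, the minimum
$$\psi(\theta')=\min_{\tau_-\le\tau\le\tau_+}\mathcal L(\theta',\tau)$$
is attained only in the interior. The function $u+\psi$ is semiconcave, and $\psi'(\theta_0)=0$.

We check that the graph of $(u+\psi)'$ lies in $\mathcal R$. Let $x'$ be a point of this graph, over $\theta'$. For every minimizing $\tau$ we have $x'=\sigma_\tau(x)$ with $x\in\gamma$ and $\Delta(x,\tau)=0$. By Lemma 8, the minimizing $\tau$ fill no interval. Fix one of them. Then $\partial_\tau\mathcal L$ takes both signs arbitrarily near $(\theta',\tau)$.

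So $\Delta$ takes both signs in every small rectangle about $(x,\tau)$ in $\gamma\times\mathbb R$. In the base of this rectangle, consider the points over which $\Delta$ is somewhere positive, and those over which it is somewhere negative. Both sets are open and nonempty. By Lemma 8 they cover the base, so they intersect. Applying Lemma 10 and shrinking the rectangle gives $x'\in\mathcal R$.

Now (G) shows that $\psi=m$ on a right neighbourhood of $\theta_0$. Thus *every neighbourhood of a point in $\mathcal Z$ projects onto a set containing a right neighbourhood of its abscissa*.

There is also a uniform version. If we only require $|\tau_\pm-\tau_0|\le1$, compactness lets us bound $\mathcal L(\theta_0,\tau_\pm)-m$ away from zero. So there is $\kappa>0$ such that the projection of $\mathcal Z$ contains $[\theta_0,\theta_0+\kappa]$ whenever $(\theta_0,\tau_0)\in\mathcal Z$ and $\tau_0\in[0,1]$.

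**Step 5: edge blocks, reaching the minimal set.** We claim that the projection of $\mathcal Z$ contains a point of $\mathcal M$ that is accumulated by $\mathcal M$ from the right. This needs proof only if $\mathcal Z$ has a point over the closure $\bar J$ of a gap of $\mathcal M$.

If the part of $\mathcal Z$ over $\bar J$ is compact, it has a rightmost point. By Step 4, that point lies over the right endpoint of $J$. If this part is unbounded, use (14) to bring its points to $\tau\in[0,1]$. We obtain a point over a gap of length less than $\kappa$, and Step 4 again reaches a right endpoint. This proves the claim.

By Step 4, $\mathcal Z$ therefore lies over uncountably many points of $\mathcal M$. Using (14), we may take these points with $\tau\in[0,1]$. Those over $(0,1)$ that are not over gap endpoints are spread. This contradicts Lemma 9. ∎

A *KAM torus* of a block is the suspension of a minimal invariant graph with class in the core. Say that $\mathcal U$ *captures* it if the graph lies in $\mathcal R$.

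**Corollary 13.** *If $\mathcal U$ captures one KAM torus of a block, it captures all of them. Capture also passes from an incoming to an outgoing vertex block, when the interiors of both cores contain the energy of (S4).*

*Proof.* Let $\operatorname{graph}u'$ be a minimal invariant graph. By Proposition 12, there is a reached function $v$ of the same class. At a minimum of $v-u$, the function $v$ is differentiable and $v'=u'$. So $\mathcal R$ meets the graph, and contains it by minimality.

The heteroclinic orbit of (S4) defines a map from a long strip in the cover of the incoming annulus to the cover of the outgoing one. It commutes with $F$. In the model it sends horizontal lines to horizontal lines.

The image of a KAM circle near the heteroclinic energy is therefore a long, nearly horizontal, $F$-invariant graph $v'$. By the heteroclinic version of Lemma 10, it lies in the set $\mathcal R$ of the outgoing block.

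Apply Lemma 11 to $v$ and $v(\cdot+1)$. It gives $\theta_0$ with $v'(\theta_0)=v'(\theta_0+1)$. The periodic extension of $v'|_{[\theta_0,\theta_0+1]}$ defines a reached class in the outgoing core. Proposition 12 and the first paragraph now apply there. ∎

## 8. Proof of the theorem

Fix $U_1,\dots,U_l$, shrunk to small neighbourhoods of points of $\Sigma\times\mathbb T^n$. Take $P_*$ from Proposition 6.

**The chain.** First choose $D_0$ large enough for the edge approximation in §5.1.

Consider a vertex $p_j$ and an adjacent edge. As $E\to\infty$, the period of $\gamma_E$ tends to zero while the force stays bounded. Its momentum is therefore $y_E+o(1)$, where $y_E$ corresponds to the mean velocity $g/T(E)$. The vector $y_E$ is tangent to the edge, and $|y_E|\to\infty$.

By (S3), we can therefore fix a large $E_2$ with the following property. For small $\epsilon$, the point of the edge nearest $p_j+\sqrt\epsilon\,y_{E_2}$ is more than $D_0\sqrt\epsilon$ from the vertex. In the edge chart centred there, the torus corresponding to $\gamma_{E_2}$ is close to the level $I=0$ of the model annulus.

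Cover the energies between that of (S4) and $E_2$ by the interiors of the cores of finitely many vertex models. Then choose a neighbourhood $\mathcal O$ of $P_*$ and $\epsilon_0>0$ so that all these models, and all the edge models, give blocks for $P\in\mathcal O$ and $0<\epsilon<\epsilon_0$. Along edges, use centres spaced by a small fixed multiple of $\sqrt\epsilon$.

For each $(P,\epsilon)$ we obtain a finite chain of blocks along the polygon. Consecutive blocks are either linked by (S4) or overlap.

In an overlap, take a KAM torus of one block, together with an invariant neighbourhood of it in the suspended annulus, bounded by two nearby KAM tori. By the local maximality in (B1), this neighbourhood lies in the suspended annulus of the other block. The fundamental group of the torus injects into that of $\mathbb T^n$. So the torus meets the other block's section in an essential invariant circle, which is a graph by (B2). It is thus a KAM torus of both blocks. Capture means the same in both, since $O$ is defined by stable manifolds of flow orbits.

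Take the centres from a countable dense set, so that only countably many blocks occur as $\epsilon$ varies. Then, for $P\in\mathcal O$ outside a single negligible set, §6 holds in every block and for every $\epsilon\in(0,\epsilon_0)$. By Corollary 13, capture propagates along the whole chain.

**The orbit.** By (S0), for small $\epsilon$ the chain contains, in order, KAM tori $\mathcal T_1,\dots,\mathcal T_l$ with $\mathcal T_i\cap U_i\ne\emptyset$. Let $\mathcal U_1$ be the forward orbit of $U_1\cap\{H=e\}$. Inductively, let $\mathcal U_i$ be the forward orbit of $\mathcal U_{i-1}\cap U_i$. By minimality, $\mathcal U_1$ captures $\mathcal T_1$.

Suppose $\mathcal U_{i-1}$ captures $\mathcal T_{i-1}$. Then it captures $\mathcal T_i$. Every recurrent orbit of the annulus that starts sufficiently near $\mathcal T_i$ returns infinitely often to a compact subset of $U_i$. Any orbit of $\mathcal U_{i-1}$ asymptotic to it therefore enters $U_i$, and afterwards belongs to $\mathcal U_i$. Recurrent points are dense, so $\mathcal U_i$ captures $\mathcal T_i$.

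Hence $\mathcal U_l\neq\emptyset$, which gives the required orbit.

**Residuality.** The existence of such an orbit in $\operatorname{int}B\times\mathbb T^n$ is an open condition on $(P,\epsilon)$. So the set of $P\in\mathcal O$ for which it fails for some $\epsilon\in(0,\epsilon_0)$ is an $F_\sigma$ set. It is negligible, so it has empty interior and is meagre.

By Proposition 6, the sets $\mathcal O$ have dense union in $X$. The conclusion for the given list $U_1,\dots,U_l$ and all small $\epsilon>0$ thus holds on a residual set. Intersect these sets over all finite lists from a countable base. Finally, intersect the result with its image under $P\mapsto-P$, to cover $\epsilon<0$. ∎
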